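# Polar varieties and the Betti numbers of a singular variety of given degree

Claude

*Autonomous unpublished manuscript*

By Bézout's theorem, the $i$-th polar variety of a projective variety of degree $d$ has degree at most $d(d-1)^i$. For a manifold these degrees count the cells given by Lefschetz pencils, so they bound the Betti numbers. F. L. Zak [Za] has studied this case in detail.

For a singular variety $X$, the polar varieties only determine the Chern–Mather class [Pi]. J.-P. Brasselet and A. Weber [BW] used them to lift this class to intersection homology. MacPherson's class [MP] also involves the Mather classes of the singular strata, with integer coefficients. The cohomology of $X$ involves the same strata, each weighted by its Morse groups. The Lefschetz theorem fails in general, and an isolated point of a variety of large dimension can contribute to $H^1$.

The estimates known to us in the singular case therefore start from equations. This is so for the bounds of Milnor [Mi] and D. Zhang [Zh], for the bounds on individual Betti numbers in [BR] and [WZ], and for the bounds on hypersurface sections in [PZZ]. After a projection to $\mathbf C^{2n+1}$, the result of [Zh] bounds the Betti numbers of an $n$-dimensional affine variety of degree $d$ by a multiple of $d^{2n+1}$.

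The question is whether singularities can really produce more cohomology than Bézout's theorem allows a manifold. We show that they cannot. Call *degree* of a reduced algebraic set the sum of the degrees of its irreducible components. Then **every complex affine variety of degree $d$ satisfies**
$$\dim H^i(X;\mathbf Q)\le d(d-1)^i\qquad\text{for all } i,$$
whatever its dimension, its embedding dimension and its singularities (Theorem 7.2). A Fermat hypersurface attains $(d-1)^{i+1}$. The underlying result is Theorem 7.1, which is sharp in every degree: the weighted polar degrees of all the strata together do not exceed the polar degrees of one smooth hypersurface. As an application, we bound the terms of MacPherson's decomposition.

The proof compares $X$ with its general projection $Y$, a hypersurface. The shifted constant sheaf of $Y$ is perverse, so it is an extension of intersection complexes. We rebuild the constant sheaf of $X$ from the same complexes, each restricted to the locus where the points of $X$ above its support collide (§5). A collision of $p$ points multiplies polar degrees by at most an explicit series (§3). The nearby cycles of $Y$ provide exactly the same series (§6). Both steps need a transversality theorem for general projections of singular varieties (§4).

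## 1. Characteristic cycles and polar degrees

Varieties are reduced and complex, and sheaves have rational coefficients. Inequalities between series or cycles are coefficientwise. We put
$$H_r=\frac r{1-(r-1)t},\qquad G_r=H_1H_2\cdots H_r,\qquad G_0=1 .$$
Both series increase with $r$. The *constituents* of a perverse sheaf are its Jordan–Hölder factors. If a complex $F$ is an iterated extension of complexes $F_k$, then the constituents of ${}^p\mathcal H^jF$ occur among those of $\bigoplus_k{}^p\mathcal H^jF_k$.

Let $\mathbf C^*$ act on $E=\mathbf C^N\times\mathbf C^M$ with weight one on $\mathbf C^N$ and positive weights on $\mathbf C^M$. A *cone* is a closed stable subvariety of $E$ which is finite over $\mathbf C^N$. Complexes on a cone are assumed constructible for a stable algebraic stratification.

For an irreducible cone $\sigma$, let $\Lambda_\sigma\subset T^*E$ be its conormal variety. It is stable under a torus with basic characters $a,b$: a coordinate of weight $k$ has character $ka$, and the dual coordinate has character $b+(1-k)a$. Let $[\Lambda_\sigma]\in\mathbf Z[a,b]$ be its equivariant class, and let $k_i$ be the weights of $E$. We put
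$$\delta(\Lambda_\sigma)=[\Lambda_\sigma]\Big/\prod_i k_ia=\sum_c\delta_c\,t^{-c},\qquad t=a/b,$$
and extend $\delta$ linearly.

If $M=0$, then $\delta_c$ is the number of points of $\Lambda_\sigma\cap(L\times L')$, where $L$ and $L'$ are general affine subspaces of codimension $c$ and of dimension $c$. This is the degree of the $c$-dimensional polar variety of $\sigma$. We use three standard facts.

**1.** $\delta(\Lambda_{\sigma\times\tau})=\delta(\Lambda_\sigma)\,\delta(\Lambda_\tau)$.

**2.** A finite equivariant map of cones induces a direct image of Lagrangian cycles. It is compatible with characteristic cycles, and it preserves effectivity and $\delta$. Indeed, using the graph, the map forgets some coordinates. One intersects, properly, with the zero set of the dual coordinates and then takes a finite image. The localization formula shows that the class is divided by the characters of the forgotten coordinates. In particular all $\delta_c$ are nonnegative.

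**3.** Let $h$ be a homogeneous function, nonzero on $\sigma$. For $s\ne0$ the variety $\Lambda_\sigma+s\,d\log h$ is closed in $T^*E$, since along an arc tending to $\{h=0\}$ the Liouville form $s\,dh/h$ has a pole. Write
$$\lim_{s\to0}(\Lambda_\sigma+s\,d\log h)=\Lambda_\sigma+\partial_h\Lambda_\sigma .$$
By Ginsburg's theorem ([Gi], 3.2), this is the characteristic cycle of $(-1)^{\dim\sigma}\mathrm{Eu}_\sigma\cdot1_{\{h\ne0\}}$. Thus the effective cycle $\partial_h\Lambda_\sigma$ depends locally only on the zero set of $h$ in $\sigma$.

Let $F$ be a simple perverse sheaf not supported in $\{h=0\}$, with $CC(F)=\sum\mu_\sigma\Lambda_\sigma$. Then $F|_{h=0}[-1]$ is the kernel of $j_!j^*F\to F$, where $j$ is the inclusion of $\{h\neq0\}$. Hence
$$CC(F|_{h=0}[-1])\le\sum_{\sigma\not\subset\{h=0\}}\mu_\sigma\,\partial_h\Lambda_\sigma. \tag{1}$$

*Definition 1.1.* The *graded cycle* and the *polar series* of a complex $F$ on a cone are
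$$CC_t(F)=\sum_jt^j\,CC({}^p\mathcal H^jF),\qquad P(F)=\delta(CC_t(F)).$$

Both are subadditive in distinguished triangles. The series $P$ is multiplicative for external products and invariant under finite direct images. For a linear space $L$ we have $P(\mathbf Q_L)=1$. A related measure of a sheaf, by general linear sections, is Sawin's complexity [Sw].

**Proposition 1.2.** *Let $F$ be a complex on the cone $\mathbf C^N$, and let $x_0$ be a nonzero linear form. Then*
$$\sum_j\dim H^j(\{x_0=1\};F)\,t^j\le P(F).$$

*Proof.* We may assume that $F$ is perverse. The hyperplane $L^1=\{x_0=1\}$ is transverse to the strata. Extend it to a general flag of affine subspaces $L^1\supset L^2\supset\cdots$. By Artin's theorem and the weak Lefschetz theorem ([Be], 3.3), the group $H^j(L^c,L^{c+1};F)$ vanishes for $j\ne-c$.

By the affine index formula [ST], its dimension for $j=-c$ is $\sum\mu_\sigma n_\sigma$. Here $n_\sigma$ is the number of critical points of a general linear form $\ell$ on $\sigma_{\rm reg}\cap L^c$. These give isolated points of $\Lambda_\sigma\cap\big(L^c\times(\ell+(L^c)^\perp)\big)$. Bézout's theorem in $\mathbf P^N\times\mathbf P^N$ gives $n_\sigma\le\delta_c(\Lambda_\sigma)$. □

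## 2. A Bézout inequality which counts distinct roots

Let $\sigma$ be an irreducible cone. Consider a monic polynomial of degree $p\geq 1$ whose coefficient of $U^{p-k}$ is a regular function of weight $k$ on $\sigma$. Over an algebraic closure of the function field, write it as $\prod_{i=1}^r(U-u_i)^{e_i}$ with distinct $u_i$. Suppose that $h=\prod u_i^{e_i}$ is nonzero.

**Proposition 2.1.** $\delta(\partial_h\Lambda_\sigma)\le tH_r\,\delta(\Lambda_\sigma)$.

The point is that $r$ appears instead of $p$, although $\prod u_i$ need not be regular on $\sigma$.

*Proof.* The functions $p_k=\sum e_iu_i^k$ are regular on $\sigma$. We may assume that $p_1,\dots,p_r$ are among the coordinates of $\mathbf C^M$. The coefficients of $\prod(U-u_i)$ are regular on the normalization $\tilde\sigma$.

Put $h_0=\prod u_i$. The equation satisfied by the $u_i$ gives $h_0/u_i=\sum_{k=1}^rq_ku_i^{k-1}$, where $q_k$ is regular of weight $r-k$ on $\tilde\sigma$ and independent of $i$. Therefore, at general points of $\sigma$,
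$$h_0\,d\log h=\theta,\qquad\text{where }\ \theta=\sum_{k=1}^rq_k\,dp_k/k .$$

Let $\tilde\Lambda$ be the normalization of $\Lambda_\sigma$; it maps to $\tilde\sigma$. Let $v$ be a new variable of character $b+(1-r)a$. On $\tilde\Lambda\times\mathbf C_v$ consider the covector $\xi+v\theta$, where $\xi$ is the tautological covector. Its last $M$ coordinates are eigenfunctions of the torus, with the same characters as those of $\xi$. Let $\Theta$ be the cycle defined by their vanishing.

This intersection is proper. Indeed, every component is stable under scaling of $(\xi,v)$, so it meets $\{v=0\}$, where the intersection has dimension $N$ by fact 2.

Let $x,\xi'$ be the first $N$ coordinates of the point and of the covector. Then $\Theta$ is finite over the space $\mathbf C^{2N+1}$ with coordinates $(x,\xi',v)$. As in fact 2, its image has class $\sum\delta_ca^{N-c}b^c$, where $\delta_c=\delta_c(\Lambda_\sigma)$.

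The number $\delta_c(\Lambda_\sigma+\partial_h\Lambda_\sigma)$ counts, with multiplicities, the points of this cycle where $x\in L$, $\xi'\in L'$ and the last $M$ coordinates of the covector vanish. These points deform to isolated solutions of the same equations on $\Lambda_\sigma+s\,d\log h$, for small $s\neq0$. So their number is at most the number of isolated solutions on $\Theta$, with multiplicities, of
$$x\in L,\qquad\xi'\in L',\qquad vh_0=s. \tag{2}$$

Add variables $x_0,\xi_0$ of characters $a,b$. The quotient of $\{(x_0,x)\ne0,\ (\xi_0,\xi',v)\ne0\}$ by the torus is a $\mathbf P^{N+1}$-bundle over $\mathbf P^N$. On it $a$ and $b$ are classes of globally generated line bundles, and
$$a^{N+1}=0,\qquad b^{N+1}\big(b-(r-1)a\big)=0,\qquad\int a^{N-k}b^{N+1+k}=(r-1)^k .$$
The corresponding quotient of $\mathbf C^2\times\Theta$ compactifies $\Theta$ and is finite over this bundle.

The equations (2) extend to $c$ sections of $a$, to $N-c$ sections of $b$, and to the section $vh_0-sx_0\xi_0$ of $a+b$. Excess components contribute nonnegatively ([Fu], §12.2). So the number of isolated solutions is at most
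$$\int\Big(\sum_{c'}\delta_{c'}a^{N-c'}b^{c'}\Big)a^cb^{N-c}(a+b)=\delta_c+\sum_{k\ge1}r(r-1)^{k-1}\delta_{c+k}.$$
This is the coefficient of $t^{-c}$ in $(1+tH_r)\,\delta(\Lambda_\sigma)$. □

**Corollary 2.2.** *Let $h$ be a regular function of weight one on a cone.*

1. *The cycle $CC_t(F|_{h=0})$ is bounded by the cycle obtained from $CC_t(F)$ by replacing $\Lambda_\sigma$ with $t^{-1}\partial_h\Lambda_\sigma$ whenever $\sigma\not\subset\{h=0\}$. No such replacement increases $\delta$.*
2. $P(F|_{h=0})\le P(F)$.
3. *For complexes on $\mathbf C^N$ we have $P(F\otimes F')\le P(F)P(F')$.*

*Proof.* For 1 and 2, reduce to a simple perverse sheaf. If it is supported in $\{h=0\}$, nothing changes. Otherwise apply (1) and Proposition 2.1 with $r=1$. For 3, restrict $F\boxtimes F'$ to the diagonal one equation at a time. □

This procedure is the analogue for sheaves of the Stückrad–Vogel intersection algorithm [Vo].

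## 3. Collisions of points

Let $T\subset E$ be a cone with an equivariant morphism $\gamma:T\to\mathrm{Sym}^p\mathbf C^m$, where $\mathbf C^m$ has weight one. Let $r(s)$ be the number of distinct *nonzero* points of $\gamma(s)$. For irreducible $\sigma\subset T$, let $r(\sigma)$ be its value at a general point. It can only drop under specialization. For a graded cycle put
$$\Pi\Big(\sum\mu_\sigma(t)\Lambda_\sigma\Big)=\sum\mu_\sigma(t)\,G_{r(\sigma)}\,\delta(\Lambda_\sigma),$$
and write $\Pi(F)=\Pi(CC_t(F))$.

**Proposition 3.1.** $P(F|_{r=0})\le\Pi(F)$.

*Proof.* We use induction on the dimension of the support, for all $T$ at once. We may assume that $F$ is simple and perverse. If $r=0$ on its support, there is nothing to prove.

Otherwise let $T'\subset T\times\mathbf C^m$ be the closure of the set of pairs $(s,x)$, where $s$ is general in the support of $F$ and $x$ is a nonzero point of $\gamma(s)$. Let $F'$ be the intersection complex of $T'$ with coefficients in the pulled-back local system. It is semisimple, and $F$ is a direct summand of its direct image. We pull back $\gamma$ and $r$ to all spaces over $T$.

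Put $F''=F'|_{x=0}$; its support has smaller dimension. On $T'$, the condition $r=0$ implies $x=0$. By induction,
$$P(F|_{r=0})\le P(F''|_{r=0})\le\Pi(F'').$$
It remains to show that $\Pi(F'')\le\Pi(F)$. Write $CC(F)=\sum\mu_\sigma\Lambda_\sigma$ and $CC(F')=\sum\nu_\tau\Lambda_\tau$. Choose a general linear form $w$ on $\mathbf C^m$.

Cut $F'$ by $w(x)=0$ using (1), and then by the other coordinates of $x$ using Corollary 2.2. The components $\tau\subset\{x=0\}$ disappear at the first step. Every other $\Lambda_\tau$ is replaced by a graded cycle lying over $\tau\cap\{x=0\}$, whose $\delta$ is at most $\delta(\Lambda_\tau)$. On this set $r\le r(\tau)-1$, because a nonzero point has tended to zero. Thus
$$\Pi(F'')\le\sum_{\tau\not\subset\{x=0\}}\nu_\tau\,G_{r(\tau)-1}\,\delta(\Lambda_\tau). \tag{3}$$

Let $\rho(s,x)=(s,w(x))\in E\times\mathbf C$. We claim that $\rho_*\Lambda_\tau$ is a multiple of $\Lambda_{\rho(\tau)}$. This cycle is the image of the part of $\Lambda_\tau$ where the $\mathbf C^m$-component $\eta$ of the covector lies in $\mathbf Cw$. Its components have dimension $\dim E+1$. Since $\tau$ is finite over $E$, the locus $\eta=0$ has dimension at most $\dim E$, so it contains none of them.

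The rest is a general fibre of $[\eta]:\Lambda_\tau\setminus\{\eta=0\}\to\mathbf P^{m-1}$. Each of its components therefore meets the dense open set over which $\tau$ is smooth and immersed in $E$. There the covectors are conormal to $\rho(\tau)$, which proves the claim.

On $T\times\mathbf C$ let $h(s,u)=\prod_{x\in\gamma(s)}(u-w(x))$, the product being taken with multiplicities. The map $\rho$ is finite, and it is birational from $T'$ onto a union of components of $\{h=0\}\cap(\operatorname{supp}F\times\mathbf C)$. So the constituents of $\rho_*F'$ occur in the perverse sheaf $(F\boxtimes\mathbf Q)|_{h=0}$. By (1),
$$\sum\nu_\tau\,\rho_*\Lambda_\tau\le\sum\mu_\sigma\,\partial_h\Lambda_{\sigma\times\mathbf C}. \tag{4}$$

Discard in (4) the components lying over $\{u=0\}$. All the $\tau$ appearing in (3) remain, and the terms with $r(\sigma)=0$ disappear. By fact 3, in the other terms we may divide $h|_{\sigma\times\mathbf C}$ by the largest possible power of $u$. The quotient has at most $r(\sigma)$ distinct factors $u-w(x)$. By Proposition 2.1, what remains of $\partial_h\Lambda_{\sigma\times\mathbf C}$ has $\delta$ at most
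$$tH_{r(\sigma)}\,\delta(\Lambda_{\sigma\times\mathbf C})=H_{r(\sigma)}\,\delta(\Lambda_\sigma).$$
All its components satisfy $r\le r(\sigma)$. Now give each component in (4) the weight $G_{r-1}$ and apply $\delta$. By the claim, the right side of (3) is at most
$$\sum_{r(\sigma)\geq 1}\mu_\sigma\,G_{r(\sigma)-1}H_{r(\sigma)}\,\delta(\Lambda_\sigma)\le\Pi(F).\qquad\square$$

Let $p(s)$ be the number of all distinct points of $\gamma(s)$, and let $p(\sigma)$ be its general value on $\sigma$. Put $T_1=\{s:p(s)=1\}$.

**Corollary 3.2.** *If $F$ is perverse and $CC(F)=\sum\mu_\sigma\Lambda_\sigma$, then*
$$P(F|_{T_1})\le\sum\mu_\sigma\,G_{p(\sigma)}\,\delta(\Lambda_\sigma).$$

*Proof.* Apply Proposition 3.1 to $F\boxtimes\mathbf Q$ on $T\times\mathbf C^m$, where the cycle at $(s,v)$ is $\gamma(s)$ translated by $-v$. Then $\{r=0\}\simeq T_1$ and $r(\sigma\times\mathbf C^m)=p(\sigma)$. □

## 4. The branches of a general projection

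Let $X\subset\mathbf C^{n+1}\times\mathbf C^m$ have pure dimension $n$ and degree $d$. For a linear map $\lambda:\mathbf C^m\to\mathbf C^{n+1}$ put $\pi_\lambda(y,z)=y-\lambda z$. We only consider $\lambda$ in a dense open set for which $\pi_\lambda$ is finite on the projective closure of $X$ and birational onto a hypersurface of degree $d$. A *branch* at a point of the image is the image of the germ of $X$ at one point of the fibre. It may be singular and reducible. We write $SS$ for singular support.

**Proposition 4.1.** *For almost every $\lambda$, the following holds at every point of $\pi_\lambda(X)$. Let $Y_1,\dots,Y_p$ be the branches, and let $\xi_i\in SS(\mathbf Q_{Y_i})$ be covectors at this point. If $\sum\xi_i=0$, then all $\xi_i=0$.*

The last step of the proof is a dual form of Mather's argument [Ma] for projections of manifolds; see also [BE]. The extension of his theorem in [ABO] concerns the smooth part of a singular variety.

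*Proof.* Let $\mathcal P$ be the space of polynomial maps $\varphi:\mathbf C^m\to\mathbf C^{n+1}$ of degree at most $d$. Put
$$I=\{(\varphi,z):(\varphi(z),z)\in X\}.$$
For an affine map $\varphi=c+\lambda z$, the fibre of $I$ is the fibre of $\pi_\lambda|_X$ over $c$.

A *chart* consists of an open ball $\mathcal U\subset\mathcal P$ and open balls $B_1,\dots,B_p\subset\mathbf C^m$ with disjoint closures, all with rational centres and radii. We require each $I_i=I\cap(\mathcal U\times B_i)$ to be proper over $\mathcal U$, with fibres of at most $d$ points.

Every $\varphi=c+\lambda z$ with $c\in\pi_\lambda(X)$ lies in a chart whose balls isolate the points of its fibre. To bound the nearby fibres, compose $\pi_\lambda$ with a general projection to $\mathbf C^n$. This gives a finite map of degree $d$, and a small perturbation of its $n$ components has at most $d$ zeros near the given points. There are countably many charts, so it suffices to treat one.

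Let $\Omega\subset T^*\mathcal U$ be closed, conic, subanalytic and isotropic. Say that $\Omega$ *has order at most $k$ on $B_i$* if, for each $(\varphi,\omega)\in\Omega$, the covector $\omega$ extends to a linear form $\tilde\omega$ on $\mathbf C[z]^{n+1}$ such that:

- $\tilde\omega$ is annihilated by an ideal of colength at most $k$ with zeros in $\overline{B_i}$;
- for every $g\in\mathbf C[z]$, the restriction to $\mathcal P$ of $g\tilde\omega=\tilde\omega(g\,\cdot)$ belongs to the fibre of $\Omega$ at $\varphi$.

Let $\mathcal M_i$ be the direct image of $\mathbf Q_{I_i}$ on $\mathcal U$. The set $I$ is the inverse image of $X$ under a submersion. By [KS], 5.4.4 and 5.4.5, every covector in $SS(\mathcal M_i)$ has the form $\chi\mapsto\langle\xi,\chi(z)\rangle$ with $z\in B_i$. A polynomial $g$ acts on it by the scalar $g(z)$. So $SS(\mathcal M_i)$ has order at most one.

Recall that $(\varphi,\omega)\in\Omega\,\hat+\,\Omega'$ if there are sequences $(\varphi_\nu,\omega_\nu)\in\Omega$ and $(\varphi'_\nu,\omega'_\nu)\in\Omega'$ with
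$$\varphi_\nu,\varphi'_\nu\to\varphi,\qquad\omega_\nu+\omega'_\nu\to\omega,\qquad|\varphi_\nu-\varphi'_\nu|\,|\omega_\nu|\to0 .$$
This operation preserves closed conic subanalytic isotropic sets, and $SS(F\otimes F')\subset SS(F)\,\hat+\,SS(F')$ ([KS], 6.2.8, 6.4.5 and 8.3.18).

Orders add under $\hat+$, as long as their sum is at most $d$. Indeed, the ideals of colength at most $d$ with zeros in $\overline{B_i}$ form a compact family. Modulo any of them, a given polynomial has a representative of degree at most $d$, with uniformly bounded coefficients. After passing to a subsequence, the intersections of the two annihilating ideals converge. The forms $\tilde\omega_\nu+\tilde\omega'_\nu$ then converge pointwise to a form $\tilde\omega$ annihilated by the limit ideal. For the same reason $|g\tilde\omega_\nu|\le C_g|\omega_\nu|$ on $\mathcal P$. So the sequences $g\tilde\omega_\nu$ and $g\tilde\omega'_\nu$ show that $g\tilde\omega$ restricts to an element of $\Omega\,\hat+\,\Omega'$.

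Let $C_i\subset\mathcal U$ be the image of $I_i$. The Koszul complex
$$0\to\mathbf Q_{C_i}\to\mathcal M_i\to\textstyle\bigwedge^2\mathcal M_i\to\dots\to\bigwedge^d\mathcal M_i\to0$$
is exact, and exterior powers are summands of tensor powers. Hence $SS(\mathbf Q_{C_i})$ lies in a set $\Omega_i$ of order at most $d$ on $B_i$. The iterated sum $\Omega=\Omega_1\,\hat+\cdots\hat+\,\Omega_p$ is isotropic and contains the fibrewise sum of the $\Omega_i$.

Consider the pairs $(c+\lambda z,\omega)\in\Omega$ such that $\omega$ kills the constant maps. On this subanalytic set the Liouville form vanishes, and it equals $\omega(d\lambda\cdot z)$. Apply Sard's theorem to the map $\lambda$ on its strata. For almost every $\lambda$ and for all $c$ we obtain:

$(*)$ *if $(c+\lambda z,\omega)\in\Omega$ and $\omega$ kills the constant maps, then $\omega$ kills all affine maps.*

Fix such a $\lambda$. Let $\omega_i\in\Omega_i$ be covectors at $c+\lambda z$ whose sum kills the constants, and put $\tilde\omega=\sum\tilde\omega_i$. Every $g\tilde\omega$ restricts to an element of $\Omega$. By $(*)$, if $g\tilde\omega$ kills the constants, so do all the $z_jg\tilde\omega$. By induction on the degree, $\tilde\omega=0$. The $\tilde\omega_i$ have disjoint supports, so all $\omega_i=0$.

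In particular the slice $\{c+\lambda z:c\in\mathbf C^{n+1}\}$ is noncharacteristic for each $\mathbf Q_{C_i}$. By [KS], 5.4.13, the covectors $\xi_i$ are restrictions of covectors $\omega_i\in\Omega_i$. If $\sum\xi_i=0$, we have just seen that these vanish. □

From now on we fix such a projection $\pi:X\to Y=\{f=0\}\subset\mathbf C^{n+1}$, with $f$ reduced. Put $K=\mathbf Q_Y[n]$.

Let $U$ be a classical open subset of $\mathbf C^{n+1}$, or a variety étale over $\mathbf C^{n+1}$. Suppose that the inverse image of $X$ over $U$ is a disjoint union of open and closed parts $V_1,\dots,V_p$. Let $Y_i\subset U$ be their images. For nonempty $A\subset\{1,\dots,p\}$ put
$$Q_A=\mathbf Q_{\bigcap_{i\in A}Y_i}[n+1-|A|].$$

**Corollary 4.2.**

1. *Each $Q_A$ is perverse. The sheaf $\mathbf Q_{\bigcup_{i\in A}Y_i}[n]$ is an iterated extension of the $Q_B$ with $\emptyset\ne B\subset A$, each taken once.*
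2. *If $j\notin A$, no nonzero subquotient of $Q_A$ is supported in $Y_j$.*

*Proof.* Near any point, the $Y_i$ are unions of disjoint sets of branches. By Mayer–Vietoris and [KS], 5.4.14, the set $SS(\mathbf Q_{Y_i})$ lies in the sum of the singular supports of the branches of $Y_i$. So Proposition 4.1 holds for the $Y_i$, and $SS(Q_A)\subset\sum_{i\in A}SS(\mathbf Q_{Y_i})$.

Each $\mathbf Q_{Y_j}[n]$ is perverse, since $Y_j$ is a hypersurface. Suppose that $S$ is perverse and that $SS(S)$ meets $SS(\mathbf Q_{Y_j})$ only in the zero section. Then $S\otimes\mathbf Q_{Y_j}[-1]$ is perverse, by noncharacteristic restriction to the diagonal. With Mayer–Vietoris this gives 1. If moreover $S$ is supported in $Y_j$, then $S[-1]$ is perverse, so $S=0$. This gives 2. □

## 5. The constant sheaf as an extension of intersection complexes

In this section and the next, $X$ is also a cone.

Let $S=IC(Z,\mathcal L)$ be a constituent of $K$. Let $p(Z)$ be the number of points of $X$ above a general point of $Z$, and let $\tilde Z$ be the normalization of $Z$. Since $\pi$ is finite and $\tilde Z$ is normal, these points define a morphism
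$$\gamma:\tilde Z\to\mathrm{Sym}^{p(Z)}\mathbf C^m .$$
The collision locus $\tilde Z_1$ has a finite map to $X$, given by the unique point of the cycle. Put $\tilde S=IC(\tilde Z,\mathcal L)$.

**Proposition 5.1.** *The complex $\mathbf Q_X[n]$ is an iterated extension of the direct images of the complexes $\tilde S|_{\tilde Z_1}$, where $S$ runs over the constituents of $K$ with their multiplicities.*

*Proof.* We use a variant of the Ran space. Let $\mathcal R$ be the set of nonempty subsets of fibres of $\pi$. A basis of its topology is formed by the sets $\mathcal R(V)=\{A:A\subset V\}$, for $V$ open in $X$. The projection $q:\mathcal R\to Y$ and the inclusion of singletons $\iota:X\to\mathcal R$ are continuous.

For $U$ open in $Y$ and $V$ open and closed in $\pi^{-1}(U)$, put
$$\Gamma_V(F)=Rq_*(F|_{\mathcal R(V)})\in D^+(U).$$
The stalk of $\Gamma_V(F)$ at $y$ is the stalk of $F$ at $A=V\cap\pi^{-1}(y)$, or zero if $A$ is empty. Indeed, the sets $\mathcal R(V\cap\pi^{-1}U')$ with $y\in U'$ form a basis of neighbourhoods of $A$. Every stalk of $F$ arises in this way. So the functors $\Gamma_V$ are exact and commute with restriction to locally closed subsets of $Y$. They also commute with direct images from such subsets, hence with exceptional restrictions.

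Fix a Whitney stratification of $Y$ with connected strata, over each of which $\pi$ is a covering. Consider the complexes $F$ on $\mathcal R$ for which all $\Gamma_V(F)$ are constructible for this stratification. Glue the standard $t$-structures on the sets $q^{-1}(W)$, each shifted by the dimension of the stratum $W$ ([BBD], 1.4.10). Then $F$ lies in the heart if and only if all $\Gamma_V(F)$ are perverse, and each $\Gamma_V$ is $t$-exact. We have $\Gamma_V(\mathbf Q_{\mathcal R})=\mathbf Q_{\pi(V)}$, and $\pi(V)$ is a hypersurface. Thus $\mathbf Q_{\mathcal R}[n]$ lies in the heart.

Over a stratum $W$, the heart consists of finite-dimensional diagrams on the nonempty subsets of a fibre, equivariant under monodromy. It has finite length. The sets $\{|A|\le k\}$ are open, so a simple object is supported on subsets of a single cardinality. The glued heart therefore has finite length, and its simple objects are the intermediate extensions of these simple objects ([BBD], 1.4.26).

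Let $F$ be a constituent of $\mathbf Q_{\mathcal R}[n]$ coming from the stratum $W$. Suppose that it is nonzero at a proper subset $A$ of a fibre over $y\in W$. Choose a small neighbourhood $U$ of $y$ and a set $V$ with $V\cap\pi^{-1}(y)=A$. Then $\Gamma_V(F)$ is a nonzero subquotient of $\mathbf Q_{\pi(V)}[n]$ supported in $W\cap U$. But $W\cap U$ lies in every branch at $y$, which contradicts Corollary 4.2.

So $F$ is the intermediate extension of a simple local system $\mathcal L$ placed on the full fibres over $W$. Hence $\Gamma_X(F)=S=IC(Z,\mathcal L)$, where $Z=\overline W$. Since $\Gamma_X(\mathbf Q_{\mathcal R}[n])=K$, this matches the constituents of $\mathbf Q_{\mathcal R}[n]$ with those of $K$.

Let $e:\tilde Z\to\mathcal R$ send $s$ to the support of $\gamma(s)$. This map is continuous. The set $e^{-1}\mathcal R(V)$ is open and closed in the part of $\tilde Z$ above $U$. So $\Gamma_V(Re_*\tilde S)$ is a direct summand of $S|_U$, and $Re_*\tilde S$ satisfies the strict support and cosupport conditions. It agrees with $F$ over $W$, hence $F\simeq Re_*\tilde S$.

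Finally, the formula for the stalks shows that $\iota^*Re_*\tilde S$ is the direct image of $\tilde S|_{\tilde Z_1}$. Apply $\iota^*$ to a composition series of $\mathbf Q_{\mathcal R}[n]$. □

Write $CC(\tilde S)=\sum_{\sigma\subset\tilde Z}\mu_\sigma(\tilde S)\Lambda_\sigma$. Proposition 5.1 and Corollary 3.2 give
$$P(\mathbf Q_X)\le t^n\sum_S\ \sum_{\sigma\subset\tilde Z}\mu_\sigma(\tilde S)\,G_{p(\sigma)}\,\delta(\Lambda_\sigma). \tag{5}$$

## 6. The nearby cycles of the projected hypersurface

Let $\psi$ and $\phi$ be the perverse sheaves of nearby and vanishing cycles of $f$, with constant coefficients. There is an exact sequence $0\to K\to\psi\to\phi\to0$. Put $\alpha=t^nP(\psi)$ and $\beta=t^nP(\phi)$. These are polynomials in $t$. The next identity is close to the formula of Parusiński and Pragacz [PP] for the Milnor class.

**Proposition 6.1.** $\sum_{s\ge0}\alpha\,(t\beta)^s=H_d$.

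*Proof.* Let $\Gamma\subset T^*\mathbf C^{n+1}$ be the closure of the set of covectors proportional to $df$ over $\{f\neq0\}$. By [Gi], 5.5, the divisor of $f$ on $\Gamma$ is $CC(\psi)$.

By Euler's identity, the nonzero levels of the function $\langle y,\xi\rangle$ on $\Gamma$ are the graphs of the multiples of $d\log f$. By fact 3, its divisor is the zero section plus $CC(K)$. The two functions have characters $da$ and $a+b$. Hence
$$(1+t^{-1})P(\psi)=d\,\big(t^{-n-1}+P(K)\big).$$
Since $t^nP(K)=\alpha-\beta$, this reads $(1-(d-1)t)\,\alpha=d\,(1-t\beta)$. □

**Proposition 6.2.** *Let $S$ have support $Z$ and multiplicity $\mu$ in $K$. Then its multiplicity is at least $p(Z)\mu$ in $\psi$, and at least $(p(Z)-1)\mu$ in $\phi$.*

*Proof.* Put $p=p(Z)$, and let $D$ be the monodromy of $\psi$ minus the identity. It factors as $\psi\to\phi\to\psi$. The second map is injective, since $\mathbf Q[n+1]$ has no subobject supported in $Y$. Thus $\ker D=K$, and
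$$\ker D^{k+1}/\ker D^k\simeq K\cap\operatorname{im}D^k .$$
It suffices to show that $K/(K\cap\operatorname{im}D^{p-1})$ has no constituent with support $Z$.

Near a general point of $Z$ write $f=f_1\cdots f_p$ according to the branches. Let $g=(f_1,\dots,f_p)$, and let $\psi_0$ be the perverse sheaf of nearby cycles of $t_1\cdots t_p$ on $\mathbf C^p$. Its structure is classical (see [Sa], §3.6). Its constituents are shifted constant sheaves of coordinate subspaces. The image of $D^{p-1}$ on $\psi_0$ is the subobject $\mathbf Q_{\{0\}}$ of $\ker D$.

By Corollary 4.2, the functor $g^*[n+1-p]$ takes these constituents to perverse sheaves. So it is exact on the subquotients of $\psi_0$. The base change morphism $g^*\psi_0[n+1-p]\to\psi$ commutes with $D$ and is the identity on $K$. Hence the subobject $Q_{\{1,\dots,p\}}$ of $K$ lies in $\operatorname{im}D^{p-1}$.

The quotient of $K$ by this subobject is an extension of the $Q_A$ with $|A|<p$. Since $Z$ lies in all the branches, this quotient has no subquotient supported in $Z$, by Corollary 4.2. □

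We also need a count of sequences of sets. It is a form of the identity of Carlitz, Scoville and Vaughan [CSV].

**Lemma 6.3.** *For a nonempty finite set $A$,*
$$\sum|A_0|\,(|A_1|-1)\cdots(|A_s|-1)\;t^{|A_0|+\dots+|A_s|-|A|}=G_{|A|}.$$
*The sum runs over all $s\ge0$ and all sequences of nonempty sets with union $A$.*

*Proof.* Put $p=|A|$. Multiply the left side by $t^p$ and allow the union to be any nonempty subset of $A$. The sum becomes
$$\frac{pt(1+t)^{p-1}}{(1+t)^p-pt(1+t)^{p-1}}=tH_p .$$
This series counts the nonempty words in $p$ letters with no two consecutive letters equal. Sort these words by the order in which the letters first appear. Those which use exactly $k$ given letters are counted by $k!\,t^k/\prod_{j<k}(1-jt)=t^kG_k$. The lemma follows by induction on $p$. □

**Proposition 6.4.** *The right side of (5) is at most $H_d$.*

*Proof.* Summing over the constituents of $K$, put
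$$\Psi=\bigoplus_SS^{\oplus p(Z)},\qquad\Phi=\bigoplus_SS^{\oplus(p(Z)-1)},\qquad\mathcal B_s=\Psi\otimes\Phi^{\otimes s}[-s(n+1)].$$
Corollary 2.2 and Propositions 6.1 and 6.2 give
$$t^n\sum_sP(\mathcal B_s)\le\sum_s\alpha\,(t\beta)^s=H_d. \tag{6}$$

Fix a support $Z$ and an irreducible cone $\sigma\subset\tilde Z$. For a perverse sheaf $F$ on $\mathbf C^{n+1}$, take its constituents with support exactly $Z$ and lift them to intersection complexes on $\tilde Z$. Let $m_\sigma(F)$ be the total multiplicity of $\Lambda_\sigma$ in their characteristic cycles. By fact 2, the constituents with support $Z$ contribute $\sum_\sigma m_\sigma(F)\,\delta(\Lambda_\sigma)$ to $P(F)$. In view of (6), it suffices to prove
$$\sum_{s,j}m_\sigma({}^p\mathcal H^j\mathcal B_s)\,t^j\ \ge\ G_{p(\sigma)}\,m_\sigma(K). \tag{7}$$

Let $\tilde y$ be a general point of $\sigma$, with image $y\in Z$. Choose an étale neighbourhood $U$ of $y$ over which $X$ splits into parts $V_i$, one for each point of $\pi^{-1}(y)$. Let $A$ be the set of indices of the points of $\gamma(\tilde y)$, so that $|A|=p(\sigma)$.

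The connected component of $\tilde Z\times_{\mathbf C^{n+1}}U$ through $\tilde y$ is the normalization of an irreducible component $Z'$ of the inverse image of $Z$ in $U$. On this connected component, the number of points of the cycle lying in each $V_i$, counted with multiplicities, is constant. Hence $Z'\subset Y_i$ if and only if $i\in A$.

Pull-back to $U$ is exact. It preserves semisimplicity, since a semisimple representation remains semisimple on a subgroup of finite index. So $m_\sigma$ is computed additively from the constituents on $U$ with support $Z'$, and it makes sense for perverse sheaves on $U$.

Such a constituent can occur in $Q_B$ only if $B\subset A$, because of its support. By Corollary 4.2 we must also have $B\supset A$. Therefore
$$m_\sigma(K)=m_\sigma(Q_A).$$

Above the support of any constituent of $Q_B$ there are at least $|B|$ points of $X$. So $\Psi|_U$ and $\Phi|_U$ contain the direct summands
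$$\bigoplus_B(Q_B^{\rm ss})^{\oplus|B|}\qquad\text{and}\qquad\bigoplus_B(Q_B^{\rm ss})^{\oplus(|B|-1)},$$
where "ss" denotes semisimplification. Each sequence $A_0,\dots,A_s$ with union $A$ thus contributes $|A_0|(|A_1|-1)\cdots(|A_s|-1)$ direct summands
$$Q_{A_0}^{\rm ss}\otimes\dots\otimes Q_{A_s}^{\rm ss}[-s(n+1)] \tag{8}$$
to $\mathcal B_s|_U$. Different sequences give different summands.

Without semisimplification, this tensor product is $Q_A[-j]$, where $j=\sum|A_k|-|A|$. It is an iterated extension of the tensor products of constituents whose direct sum is (8). So ${}^p\mathcal H^j$ of (8) contains all the constituents of $Q_A$, with their multiplicities. Summing over the sequences and applying Lemma 6.3, we obtain (7). □

## 7. The bound for Betti numbers

We can now treat arbitrary varieties, possibly reducible and of mixed dimension.

**Theorem 7.1.** *Every cone $X\subset\mathbf C^N$ of degree $d$ satisfies*
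$$P(\mathbf Q_X)\le\sum_{i\ge0}d(d-1)^i\,t^i .$$

*Proof.* If $X$ has pure dimension, enlarge the ambient space if necessary and combine (5) with Proposition 6.4.

In general, let $X_k$ be the components of $X$, and let $n=\dim X$. Replace $X_k$ by $X_k\times\mathbf C^{n-\dim X_k}\subset\mathbf C^N\times\mathbf C^n$. The union has pure dimension $n$ and degree $d$, and its section by $\mathbf C^N\times\{0\}$ is $X$. Apply Corollary 2.2. □

**Theorem 7.2.** *Every closed subvariety $X\subset\mathbf C^N$ of degree $d$ satisfies*
$$\dim H^i(X;\mathbf Q)\le d(d-1)^i\qquad(i\ge0).$$
*More generally, if $X_1,\dots,X_k\subset\mathbf C^N$ have degrees $d_1,\dots,d_k$, then the Poincaré polynomial of $X_1\cap\dots\cap X_k$ is at most $H_{d_1}\cdots H_{d_k}$.*

*Proof.* Apply Theorem 7.1 to the cones over the projective closures. Take the tensor product of their constant sheaves, and use Corollary 2.2 and Proposition 1.2. □

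No transversality or properness of the intersection is needed.

**Corollary 7.3.** *Let $X$ be a projective variety of dimension $n$ and degree $d$. Then*
$$b_i(X)\le\sum_{\substack{0\le k\le\min(i,\,2n-i)\\ k\equiv i\ (2)}}d(d-1)^k,\qquad\sum_ib_i(X)\le\sum_{k=0}^n(n+1-k)\,d(d-1)^k .$$

*Proof.* A general hyperplane $L$ is transverse to a Whitney stratification of $X$. So there is a Gysin sequence
$$H^{i-2}(X\cap L)\to H^i(X)\to H^i(X\setminus L).$$
The last group is bounded by Theorem 7.2 and vanishes for $i>n$. Use induction on $n$. □

Write $1_X=\sum n_W\mathrm{Eu}_W$, so that MacPherson's class is $c_*(X)=\sum n_W\,c^M_*(W)$. This is the decomposition lifted to $\bigoplus IH_*(W)$ in [BW]. Let $N^i(W)$ be the $i$-th polar variety of $W$.

**Corollary 7.4.** *For $X$ as in Corollary 7.3, and for all $i\geq 0$ and $0\le k\le n$,*
$$\sum_{\dim W=k}|n_W|\deg N^i(W)\le\sum_{l=0}^{n-k+i}d(d-1)^l .$$

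*Proof.* Let $CX$ and $CW$ be the affine cones. Up to sign, $n_W$ is the alternating sum of the multiplicities of $\Lambda_{CW}$ in the cycles $CC({}^p\mathcal H^j\mathbf Q_{CX})$. Only $j\le n+1$ occurs. Each multiplicity, times $\deg N^i(W)$, contributes to the coefficient of $t^{j-k-1+i}$ in $P(\mathbf Q_{CX})$. Apply Theorem 7.1. □

## 8. Examples

*Example 8.1.* Let $X$ be the cone over a smooth hypersurface of degree $d\geq 2$ and dimension $n$. Its polar degrees are $d(d-1)^i$. The complex link of the vertex is a wedge of $(d-1)^{n+1}$ spheres of dimension $n$. Thus
$$P(\mathbf Q_X)=\sum_{i=0}^nd(d-1)^it^i+(d-1)^{n+1}t^{n+1}.$$
So every coefficient in Theorem 7.1 is attained.

For Verdier's singularity $z_0z_3=z_1z_2$ we get $2+2t+2t^2+t^3$. At $t=-1$, the last term gives the coefficient $-1$ of the vertex in MacPherson's class, in agreement with [BW], §7.

*Example 8.2.* Let $X\subset\mathbf C^{2n}$, with $n\ge2$, be the union of two smooth connected $n$-folds of degrees $e$ and $e'$, meeting transversally in $ee'$ points. These points contribute $ee'-1$ to $b_1(X)$, and a general hyperplane section misses all of them. So the low Betti numbers of a singular variety cannot be bounded through its general sections. In §5 the points reappear as the collision locus on the intersection of the two projected components.

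*Example 8.3.* For $i\geq 1$, the hypersurface $x_0^d+\dots+x_i^d=1$ has $b_i=(d-1)^{i+1}$. So the largest $i$-th Betti number of an affine variety of degree $d$ lies between $(d-1)^{i+1}$ and $d(d-1)^i$. We do not know whether it equals the first number. We also do not know whether Theorem 7.2 holds with finite coefficients, since §3 uses the splitting of a finite direct image.
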